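# A draw in the strong Ramsey game on the infinite complete graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite graph $H$ for which the strong Ramsey game $\mathcal R(K_\omega,H)$ is a draw. This answers a question of Hefetz, Kusch, Narins, Pokrovskiy, Requilé and Sarid. Such draws were previously known only for hypergraphs of uniformity at least three, and for graphs on two disjoint boards. Our target can be taken planar and bipartite, or bipartite of arbitrarily high connectivity. It can also be chosen so that the draw survives any prescribed head start for the first player.

## 1. Introduction

In the *strong Ramsey game* $\mathcal R(B,H)$, two players alternately claim unclaimed edges of a board $B$. The first to own a copy of the finite graph $H$ wins. The game is a *draw* if neither player has a winning strategy.

By Ramsey's theorem and strategy stealing, the first player wins $\mathcal R(K_n,H)$ for all large $n$. Beck [2, 3] asked whether, for a clique $H$, she can win in a number of moves independent of $n$. Equivalently, does she win on the countably infinite complete graph $K_\omega$? Hefetz, Kusch, Narins, Pokrovskiy, Requilé and Sarid [8] asked whether there is *any* graph $H$ for which $\mathcal R(K_\omega,H)$ is a draw. The best previous results are as follows.

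- Hefetz et al. [8] found a draw on the infinite complete 5-uniform hypergraph.
- David, Hartarsky and Tiba [7] proved that the two-board game $\mathcal R(K_\omega\sqcup K_\omega,K_6\setminus K_4)$ is a draw, and found a 4-uniform draw on one board.
- Ai, Gao, Xu and Yan [1] found infinitely many graphs that give a draw on $K_\omega\sqcup K_\omega$.
- Bowler and Ortmüller [5] found infinitely many 3-uniform draws on one board.

In the other direction, the first player wins on $K_\omega$ when the target is $K_4$ [4], a cycle [1], or $K_5\setminus K_3$ [6]. The question for graphs on one board is stated as open in [1] and [5]. We answer it.

**Theorem 1.** *Let $H_0$ be obtained from $K_{2,10^6}$ by attaching $2000$ pendant edges to each of $600\,000$ of its vertices of degree two. Then $\mathcal R(K_\omega,H_0)$ is a draw.*

All the previous drawing strategies use a vertex of degree two in the target, and Hefetz et al. also asked whether such a vertex is necessary. It is not, even for graphs.

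**Theorem 2.** *For all integers $d,h\ge1$ there is a $d$-connected bipartite graph $H$, planar if $d=1$, with the following properties.*

1. *For every graph $B$ containing $K_\omega$, the game $\mathcal R(B,H)$ is a draw. The second player can avoid losing even if the first player claims $h$ edges on her first turn.*
2. *There is a constant $C$ such that, for every $n$, the first player cannot force a win in $\mathcal R(K_n,H)$ in fewer than $n-C$ of her own moves.*

**Corollary 3.** *Every finite graph is an induced subgraph of a connected graph $H$ for which $\mathcal R(K_\omega,H)$ is a draw.*

We do not decide the game on $K_\omega$ for cliques, or for $K_6\setminus K_4$.

**Method.** We call the player whose strategy we describe Blue (he), and his opponent Red (she). Our targets contain $K_{2,5k}$. Blue builds the target with an overhead of at most about $3k$ moves, not counting exchanges in which one player merely blocks the other. He also defends a single pair of vertices, with the aim of imposing an overhead of about $5k$ on Red. She must then keep blocking him forever.

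The difficulty on one board is that Red's blocking moves form an arbitrarily large star, which she can use in her own copy. We therefore give $3k$ vertices of the large side of $K_{2,5k}$ a high degree. To keep pace, Red must reveal most of these vertices before the unbounded blocking begins. Blue then chooses where her star will be centred.

Drawing by an endless sequence of threats, made from a suitably chosen side, is an idea from [8] and [7]. From [1] we take the construction of $K_{2,t}$ out of a large star, and the parity defence of a pair. The high-degree vertices, and the count that makes the argument work on one board, are new.

## 2. Admissible graphs

Fix a board $B$ and an infinite clique $\Omega\subseteq B$. An edge of $B$ is *free* if it is unclaimed. A vertex is *fresh* if it lies in $\Omega$ and meets no claimed edge. Only finitely many edges are claimed at any time, so fresh vertices always exist.

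Let $g,w,k$ be positive integers with
$$
w\ge 2000g,\qquad k\ge 100w,\qquad 20\mid k. \tag{1}
$$
Let $J$ be a finite graph with a distinguished independent set of $5k$ vertices, called *pages*. The pages are divided into a set $X_1$ of $3k$ *heavy* pages and a set $X_2$ of $2k$ *light* pages. Form $H(J)$ by adding two new vertices, the *hubs*, and joining each of them to every page.

Let $F\subseteq F'$ be subgraphs of $J$ containing the same pages. We call $F'$ a *quick extension* of $F$ if $e(F')-e(F)\le g$ and the following holds.

> Suppose Blue owns a copy of $F$ in $\Omega$, and $Y$ is a set of at most two vertices. In $e(F')-e(F)$ moves he can obtain a copy of $F'$ with the pages in the same places, adding only vertices that are fresh when first used. He can do this even if, between any two consecutive ones of these moves, finitely many edges meeting $Y$ and at most one other edge are claimed.

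Write $F\rightsquigarrow F'$ if $F'$ is reached from $F$ by a possibly empty sequence of quick extensions. We regard $X_1$ and $X_2$ as edgeless graphs.

**Definition.** The graph $H(J)$ is *admissible* if the following conditions hold.

- **(A1)** In $J$, every heavy page has degree $w$, and every other vertex has degree at most $g$.
- **(A2)** There is a subgraph $J'\subseteq J$ with $X_1\rightsquigarrow J'$, with $J'\cup X_2\rightsquigarrow J$, and with $e(J)-e(J')\le 2kg$.

**Example.** Adding a pendant edge is a quick extension. So we may take $g=1$ and let $J$ consist of $3k$ disjoint stars with $w$ edges each, centred at the heavy pages, together with $2k$ isolated light pages. The resulting admissible graph is connected, planar and bipartite. For $w=2000$ and $k=200\,000$ it is $H_0$.

All our results follow from the next proposition and its proof.

**Proposition 4.** *Let $H=H(J)$ be admissible. Consider a position with Blue to move, in which finitely many edges are claimed and at most $k/10$ of them are red. Let $p$ be any vertex of $\Omega$. Then Blue has a strategy under which Red never owns a copy of $H$ unless Blue has already completed one. Moreover, Blue's copy has $p$ as a hub, and all its other vertices were fresh in the initial position.*

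## 3. The strategy

Each move of Blue is either a *guard move* or a *building move*. A red edge is *answered* if Blue's next move is a guard move. The initial red edges, and the last red edge of the finite play under consideration, count as unanswered.

### 3.1. The guard

For a pair of vertices $G=\{a,b\}$, call a vertex $x\notin G$ *open* if one of $ax,bx$ is red and the other is free. Put
$$
\varphi(G)=2\cdot\#\{\text{common red neighbours of }a,b\}+\#\{\text{open vertices}\}.
$$
This is at most the number of red edges meeting $G$. A blue move never increases $\varphi(G)$, and a red move increases it by at most one.

Blue chooses at most one *guarded pair* $G$ during the whole game. Once it is chosen, its vertices are never regarded as fresh. Initially all pairs are *eligible*; this may be restricted in Stage 4 below. On each turn Blue does the following.

1. If $G$ has not been chosen and some eligible pair meets at least $10k-1$ red edges, he chooses such a pair as $G$. We then say that $G$ is *triggered*.
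2. If $G$ has been chosen and $\varphi(G)=10k-1$, he makes a guard move: he claims the free edge between $G$ and an open vertex. An open vertex exists because $\varphi(G)$ is odd. In all other situations he makes the next building move of Section 3.2.

In one case of Stage 4, Blue chooses $G$ without a trigger, at a moment when it meets at most $10k-2$ red edges.

**Lemma 5.** *The vertices of $G$ never have $5k$ common red neighbours. Every answered edge has the form $ax$, where $G=\{a,b\}$, $x\notin G$, and $bx$ is red or free when $ax$ is claimed.*

*Proof.* When $G$ is triggered it meets exactly $10k-1$ red edges, since it met at most $10k-2$ on the previous turn. By induction, once $G$ is chosen we have $\varphi(G)\le 10k-2$ after each blue move and $\varphi(G)\le 10k-1$ at all times. This proves the first statement. It also shows that every answered edge increases $\varphi(G)$, which gives the second. ∎

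We will use the following consequence repeatedly.

> **(O)** After a building move and before the next one, Red claims at most one unanswered edge. All other edges claimed in this interval, by either player, meet $G$.

### 3.2. The building moves

**Stage 1.** Blue joins $p$ to $6k$ fresh vertices, one at a time. Call this set of vertices $P$.

**Stage 2.** He chooses a fresh vertex $q$ and claims free edges from $q$ to $P$ until none is left. Let $s$ be the number of blue edges from $q$ to $P$ at the end of this stage, and let $j=6k-s$ be the number of red ones.

During Blue's first $9k$ turns Red has fewer than $10k-1$ edges, so all these turns are building moves. Blue is the first to claim an edge from $q$ to $P$. Therefore
$$
s\ge 3k,\qquad j\le 3k .
$$

**Stage 3.** He takes $3k$ of the blue neighbours of $q$ in $P$ as his heavy pages, and builds $J'$ on them by quick extensions.

If $s\ge5k$, he now skips to Stage 6. Otherwise, the moment at which he is about to make his next building move is called the *checkpoint*.

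**Stage 4.** Put $r=k/20$. Let $S$ be the set of vertices other than $p,q$ whose red degree at the checkpoint is at least $w/2$. Blue names the vertices $p,q$ as $z,z'$ in some order, according to the position at the checkpoint.

- *Case I: $G$ has already been chosen.* He takes $z=q$ if $p\in G$, and $z=p$ otherwise.
- *Case II: $G$ has not been chosen, and for one of $p,q$ at least $2r+1$ vertices of $S$ are not its red neighbours.* He calls such a vertex $z$. From now on, only pairs avoiding $z$ are eligible. Call $x\in S$ *barred* if $zx$ is blue or is not an edge of $B$. Blue claims free edges from $z$ to $S$ until at least $r$ vertices are barred.
- *Case III: neither of the above holds.* He chooses $G=\{p,q\}$ and takes $z=p$.

This stage takes no moves in Cases I and III. In all three cases, for the rest of the game,
$$
z\in G\quad\Longrightarrow\quad G=\{z,z'\}. \tag{2}
$$

We check that in Case II the stage can be carried out, and that from the checkpoint on
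$$
\text{at least $r$ vertices of $S$ are not red neighbours of $z$.} \tag{3}
$$
While the stage is unfinished, Blue has made at most $r-1$ building moves in it. By (O), Red has claimed at most $r-1$ unanswered edges since the checkpoint. She has claimed at most two answered edges at $z$, because $z\notin G$. Hence at least $(2r+1)-(r+1)=r$ vertices of $S$ are not red neighbours of $z$. Fewer than $r$ are barred, so Blue has a move. Once the stage is finished, the barred vertices give (3).

**Stage 5.** Blue claims $z'x$ for a fresh vertex $x$, called a *probe*. The probe *succeeds* if $zx$ becomes blue. If Red claims $zx$, we call that edge a *parry*.

On each subsequent building move, Blue claims $zx$ for the latest probe $x$ if this edge is free, and otherwise starts a new probe. The stage ends when $5k-s$ probes have succeeded. It may last forever.

**Stage 6.** Among $P$ and the probes there are now at least $5k$ common blue neighbours of $p$ and $q$. Blue takes $2k$ of them, other than his heavy pages, as his light pages. He builds the rest of $J$ by quick extensions. This completes the copy of $H$ required in Proposition 4.

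In Stages 3 and 6, each quick extension is played with $Y=G$ if $G$ has been chosen, and with $Y=\varnothing$ otherwise. This is legitimate by (O). If $G$ is triggered in the middle of an extension, Blue restarts that one extension. This happens at most once and costs at most $g$ building moves.

## 4. Proof of Proposition 4

### 4.1. Red's budget

Call a red edge *paid* if it is neither answered nor a parry. Put
$$
\kappa=\begin{cases}10k+j&\text{if the checkpoint has been reached,}\\ 12k&\text{otherwise.}\end{cases}
$$
In both cases $\kappa\le13k$.

**Lemma 6.** *As long as Blue has not completed his copy, the number of paid edges is at most*
$$
e(J)+\kappa+k/10+r+g+2 .
$$
*At most $7kg$ paid edges are claimed after the checkpoint.*

*Proof.* Let $\pi$ be the number of parries so far. Consider a parry $zx$ with $x\notin G$. If it were answered, then Lemma 5 and (2) would give $G=\{z,z'\}$ with $z'x$ red or free. But $z'x$ is blue. So at most two parries are answered.

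Let $\beta$ be the number of building moves so far. By (O), there are at most $k/10+\beta$ unanswered red edges. Hence there are at most $k/10+\beta-\pi+2$ paid edges. The building moves are bounded as follows.

| Stages | Building moves, at most |
|---|---|
| 1 and 2 | $6k+s$, and never more than $12k$ |
| 3 and 6 | $e(J)+g$ |
| 4 | $r$ |
| 5 | $2(5k-s)+\pi$ |

For the last row, a successful probe costs at most two building moves and a parried probe costs one. At most one probe is undecided, and then fewer than $5k-s$ have succeeded. Stages 4 and 5 occur only after the checkpoint. Since $6k+s+2(5k-s)=10k+j$, the first assertion follows.

The same count, started at the checkpoint and using (A2), bounds the number of later paid edges by
$$
r+2(5k-s)+2kg+g+2\le k/20+4k+2kg+g+2\le 7kg .\qquad∎
$$

Suppose for a contradiction that Red completes a copy of $H$ before Blue completes his. Stop the game at that moment. From now on, "hub" and "page" refer to Red's copy.

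Let $Z=G\cup\{p,q\}$, where $G$ is omitted if it was never chosen. Then $|Z|\le4$, and every red edge avoiding $Z$ is paid. Let $A$ be the set of edges of Red's copy of $J$ that avoid $Z$. These edges are paid, and $|A|\ge e(J)-4w$ by (A1).

Call a paid edge outside $A$ an *extra* edge. In particular, every paid edge that meets $Z$ or a hub is extra. By (1) we have $g+2+4w\le k/20$, so Lemma 6 gives
$$
\#\{\text{extra edges}\}\le \kappa+0.2k\le 13.2k. \tag{4}
$$
We will find more extra edges than this allows.

### 4.2. The position at the checkpoint

**Claim 1.** *If the checkpoint was reached, at least $2.9k$ heavy pages lie in $S\setminus Z$.*

*Proof.* Let $x\notin S\cup Z$ be a heavy page. More than $w/2$ of its $w$ edges in Red's copy of $J$ were claimed after the checkpoint. At most four of them meet $Z$, so at least $w/4$ of them are paid.

These edge sets are disjoint for different pages, because the pages are independent in $J$. By Lemma 6 there are at most $28kg/w\le0.014k$ such pages. Finally, $3k-0.014k-4\ge2.9k$. ∎

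**Claim 2.** *In Case II, the vertex $z$ is not a hub.*

*Proof.* Suppose it is. By (3), at least $r$ vertices of $S$ are not pages. By (A1), each of them meets at most $g$ edges of $A$. Each of them also met at least $w/2$ red edges at the checkpoint. All those edges are paid, since no guard move or probe preceded the checkpoint. So the number of extra edges is at least
$$
\frac r2\Big(\frac w2-g\Big)\ge\frac{999k}{40}>13.2k,
$$
contradicting (4). ∎

By Claim 2, the pair of hubs was eligible throughout the game. It met at least $10k-1$ red edges before Red's last move, so Blue has chosen a guarded pair $G$. By Lemma 5, $G$ is not the pair of hubs. Name the hubs $u,v$ so that
$$
v\notin G .
$$

**Claim 3.** *Case III does not occur.*

*Proof.* In Case III we have $Z=G=\{p,q\}$. At the checkpoint, each of $p,q$ was red-adjacent to all but at most $2r$ vertices of $S$. By Claim 1, they had at least $2.9k-4r=2.7k$ common red neighbours. None of these lies in $P$, since all edges from $p$ to $P$ are blue.

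Together with the $j$ red edges from $q$ to $P$, this gives at least $5.4k+j$ red edges meeting $Z$. They are paid, since no guard move or probe preceded the checkpoint.

The edges $vx$, with $x\notin Z$ a page, avoid $Z$ and so are also paid. There are at least $5k-2$ of them. In total there are at least $10.4k+j-2$ extra edges. This contradicts (4), as $\kappa=10k+j$. ∎

### 4.3. The final count

By Claim 3, the pair $G$ was triggered. At that moment it met exactly $10k-1$ red edges. Only the last of these can have been answered. They can include parries only in Case II, and then at most two, since $z\notin G$.

Let $T$ be the set of paid edges among them. Then
$$
|T|\ge10k-4,
$$
and every edge of $T$ is extra and meets $G$. There are three possibilities.

**(a) Either $z$ was never defined, or $v\ne z$.** For each page $x\notin Z$, the edge $vx$ avoids $G$, and it avoids $z$ if $z$ is defined. So it is paid, extra, and not in $T$. There are therefore at least $|T|+5k-4\ge15k-8$ extra edges, contradicting (4).

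In the two remaining possibilities $v=z$. By Claims 2 and 3 we are then in Case I, so all edges of $T$ were claimed before the checkpoint.

**(b) $v=z$ and $z'\in G$.** We show that each page $x\notin Z$ is joined to a hub by a paid edge outside $T$.

If $x$ is not a probe, take $zx$. This edge is not a parry, and it avoids $G$.

If $x$ is a probe, take $ux$. Since $x$ was fresh when Blue claimed $z'x$, the edge $ux$ was claimed later, so it is not in $T$. It avoids $z$, so it is not a parry. Suppose it was answered. Then $u\in G$, since $x\notin G$. Also $u\ne z'$, since $z'x$ is blue. Thus $G=\{u,z'\}$, and Lemma 5 says that $z'x$ was red or free when $ux$ was claimed, which is false. Hence $ux$ is paid.

Again there are at least $15k-8$ extra edges, contradicting (4).

**(c) $v=z$ and $z'\notin G$.** Now $G$ is disjoint from $\{p,q\}$, so the rule of Case I gives $z=p$.

By Claim 1, at least $2.9k$ pages $x$ lie in $S\setminus Z$. They were not fresh at the checkpoint, so they are not probes. The corresponding edges $px$ are thus not parries, and they avoid $G$. Hence they are paid and not in $T$.

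The red edges from $q$ to $P\setminus G$ are likewise paid and not in $T$. There are at least $j-2$ of them, and none meets $p$. The number of extra edges is therefore at least
$$
(10k-4)+2.9k+(j-2)>10.2k+j=\kappa+0.2k,
$$
contradicting (4).

This proves Proposition 4. ∎

## 5. Highly connected admissible graphs

**Proposition 7.** *For every $d\ge2$ there are $d$-connected bipartite admissible graphs with $k$ arbitrarily large.*

*Proof.* Put $M=4d^2$. Choose $\ell\ge d$ so large that $L=\sum_{i<d}\binom{\ell}{i}$ satisfies
$$
2d^2L\le2^\ell-L-1 .
$$

*A rooted graph $\Gamma$.* Join the root to $M2^\ell$ *base vertices*. Divide these into classes $C_\sigma$ of size $M$, indexed by the subsets $\sigma\subseteq[\ell]$. Add vertices $y_1,\dots,y_\ell$, and join $y_i$ to all of $C_\sigma$ whenever $i\in\sigma$.

Call $C_{[\ell]}$ the *port*. Call the classes with $|\sigma|<d$ *low*, and the remaining classes *middle*. Divide each middle class into pairs. This gives $(2^\ell-L-1)M/2\ge d^2LM$ pairs.

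For each of the $LM$ vertices $x$ in low classes, add $d$ new *helpers*. Join each helper to $x$ and to one vertex from each of $d$ pairs, using no pair twice in the whole construction. This completes $\Gamma$.

*The graph $J$.* Put
$$
g=e(\Gamma)+2d^2,\qquad W=2000g,\qquad w=WM2^\ell,
$$
and let $k\ge100w$ be divisible by $20$. Take copies $\Gamma_1,\dots,\Gamma_N$ of $\Gamma$, where $N=3kW+2k$, disjoint apart from their roots. The first $3kW$ copies are rooted at the heavy pages, $W$ at each. The last $2k$ are rooted at the light pages, one at each.

For each $i\ge2$, add $d$ new vertices called *links*. Join each of them to $d$ vertices in the port of $\Gamma_{i-1}$ and to $d$ vertices in the port of $\Gamma_i$, so that no port vertex is adjacent to two links. This uses at most $2d^2$ vertices of each port.

Conditions (1) and (A1) hold. The graph $H(J)$ is bipartite, with the hubs and the base vertices forming one side.

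*Connectivity.* We use two standard facts. Adding a vertex with at least $d$ neighbours to a $d$-connected graph keeps it $d$-connected. The union of two $d$-connected graphs with at least $d$ common vertices is $d$-connected.

The port and $y_1,\dots,y_\ell$ span $K_{M,\ell}$, which is $d$-connected. Adding in turn the middle classes, the helpers, the low classes and the root shows that $\Gamma$ is $d$-connected. So is each $\Gamma_i$ together with the links adjacent to it. Consecutive such graphs share $d$ links. Hence $J$ is $d$-connected, and so is $H(J)$.

*Condition (A2).* It suffices to show that adding $\Gamma_i$, together with its links to $\Gamma_{i-1}$ if $i\ge2$, is a quick extension. We can then let $J'$ be the result of the first $3kW$ steps. Each step adds at most $g$ edges.

Fix $Y$ with $|Y|\le2$. Blue uses the following operation on vertices of $\Omega\setminus Y$. Given a fresh vertex $y$, some disjoint pairs of other vertices, and optionally one further vertex $x$, he can join $y$ to $x$ and to exactly one vertex of each pair, without wasting a move.

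To do so, he first claims $yx$ if $x$ is given. On each remaining move, if an edge from $y$ to a pair he has not yet served has just been claimed, he takes the other edge to that pair. Otherwise he serves any remaining pair. All these edges avoid $Y$, so at most one of them is claimed between two of his moves. Thus after each of his moves, both edges to every unserved pair are free.

Blue first joins the root to $M2^\ell$ fresh vertices outside $Y$. Suppose he has added $y_1,\dots,y_{m-1}$, and that their neighbourhoods divide the base vertices into $2^{m-1}$ groups of equal even size. He pairs the vertices within each group and applies the operation to a fresh $y_m$. After $\ell$ such rounds he has the classes $C_\sigma$.

He next adds each helper by the operation, with $x$ its low vertex. Finally he adds each link by the operation, using $d$ pairs in each of the two ports. This is possible because each port has at least $M-2d^2-2\ge2d$ vertices that lie outside $Y$ and are not yet adjacent to a link.

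In every use of the operation, the two vertices of a pair have the same neighbours in the copy built so far. So the outcome is the required graph, up to an isomorphism fixing the pages. ∎

## 6. Proofs of the main results

**Proof of Theorems 1 and 2.** For Theorem 1, take $H=H_0$ and $h=1$. For Theorem 2, take an admissible $H$ with $k\ge10h$, from the Example if $d=1$ and from Proposition 7 if $d\ge2$.

On their first turn, either player faces at most $h\le k/10$ edges of the opponent. By Proposition 4, either player can therefore avoid losing. This proves Theorem 1 and part 1 of Theorem 2.

For part 2, regard $K_n$ as a subgraph of $K_\omega$. The second player follows Blue's strategy, choosing $p$, $G$ and all fresh vertices inside $K_n$ for as long as he can. Red cannot win during this time.

Guard moves use no fresh vertices. So every vertex that is not fresh is of one of the following kinds:

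- a vertex of $G\cup\{p,q\}$;
- an end of a paid edge;
- an end of an edge claimed by a building move, other than a move that starts a parried probe;
- the end outside $G\cup\{p,q\}$ of an answered edge or a parry.

By Lemma 6 and its proof, the number of vertices of the first three kinds is bounded in terms of $H$. Each red move accounts for at most one vertex of the last kind. Hence after $i$ red moves at most $i+O_H(1)$ vertices are not fresh, and Blue can follow the strategy for $n-O_H(1)$ rounds. ∎

**Proof of Corollary 3.** Let $F$ be a finite graph. By adding a vertex adjacent to all others, we may assume that $F$ is connected. By Ramsey's theorem and strategy stealing, there is an $n_0$ such that a player who moves first on $K_{n_0}$ can build a copy of $F$ there.

Take $H$ from the Example with $k/10\ge\binom{n_0}{2}+1$. Let $H^*$ be obtained by identifying one vertex of $F$ with a hub of $H$. Then $H^*$ is connected and contains $F$ as an induced subgraph.

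Either player, acting as Blue, picks $n_0$ fresh vertices on his first turn and builds $F$ on them. Red moves made elsewhere do not hinder this. On his next turn Red has at most $\binom{n_0}{2}+1$ edges. He now applies Proposition 4, with $p$ the appropriate vertex of his copy of $F$.

Red cannot own even a copy of $H$ before Blue owns a copy of $H^*$. So $\mathcal R(K_\omega,H^*)$ is a draw. ∎
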